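\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Almost everywhere convergence]{Almost everywhere convergence of Bochner--Riesz means on stratified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sub-Laplacian on a stratified Lie group $G$. We prove that, whenever $G$ has step two, there is a $p>2$ such that the Bochner--Riesz means of every positive order converge almost everywhere for all $f\in L^p(G)$. This was known for Heisenberg and Heisenberg-type groups. We also show that the statement is false in step three and in every higher step. Finally, we obtain a sufficient condition valid on all stratified groups, which improves that of Mauceri and Meda and contains the theorem of Carbery, Rubio de Francia and Vega.
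\end{abstract}

\maketitle

\section{Introduction}
It is an old problem to decide when the Bochner--Riesz means $(1+t^{-2}\Delta)_+^\delta f$ of $f\in L^p(\R^n)$ tend to $f$ almost everywhere (a.e.) as $t\to\infty$. For $p\ge2$, Carbery--Rubio de Francia--Vega \cite{CRV} proved convergence in the sharp range
\[
\delta>\delta(p,n):=\max\Big(0,\ n\Big(\frac12-\frac1p\Big)-\frac12\Big).
\]
A notable feature of their theorem is that $\delta(p,n)$ vanishes on an interval of exponents beyond $p=2$. Interpolation between $L^2$ and $L^\infty$ cannot detect this.

The same question can be asked of any nonnegative self-adjoint operator $L$ and its means
\[
S_t^\delta f=(1-t^{-2}L)_+^\delta f .
\]
For the Hermite operator on $\R^n$, Chen--Duong--He--Lee--Yan \cite{CDHLY} found that the critical index is $\delta(p,n)/2$. Jeong--Lee--Ryu \cite{JLR} obtained the corresponding result for the twisted Laplacian, which is the sub-Laplacian of the Heisenberg group at a fixed central frequency. In both cases the index again vanishes for $p$ close to $2$. Here we study the sub-Laplacians of arbitrary stratified groups, and ask whether this phenomenon persists.

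\subsection*{Bochner--Riesz means on stratified groups}
Let $G$ be a stratified group of step $\kappa$, with Lie algebra $\mathfrak g_1\oplus\dots\oplus\mathfrak g_\kappa$ and homogeneous dimension $Q=\sum_j j\dim\mathfrak g_j$. Given a basis $X_1,\dots,X_d$ of $\mathfrak g_1$, let $L=-\sum_jX_j^2$, and let $K^\delta$ be the convolution kernel of $S_1^\delta$. The means are defined on $L^p(G)$ when $K^\delta\in L^{p'}(G)$. We consider the property
\begin{equation}\label{ae}
K^\delta\in L^{p'}(G),\qquad \lim_{t\to\infty}S_t^\delta f=f\ \text{ a.e.\ for all } f\in L^p(G).
\end{equation}

Let $p\ge 2$. Mauceri--Meda \cite{MM} proved \eqref{ae} on every $G$ for $\delta>(Q-1)(\frac12-\frac1p)$. Horwich--Martini \cite{HM} replaced $Q$ in this condition by twice the Mihlin--H\"ormander threshold of $L$, which is at least $\dim G$. These conditions exclude small $\delta$ as soon as $p>2$. On the Heisenberg groups, Gorges--M\"uller \cite{GM} showed that every $\delta>0$ is admissible if $Q(\frac12-\frac1p)\le\frac12$. A result of the same kind for Heisenberg-type groups is the main theorem of \cite{HM}. Both proofs rest on explicit computations with special functions. For recent $L^p$ bounds on Heisenberg and M\'etivier groups, see \cite{MNSS,Si}.

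Horwich and Martini single out the following problem \cite[Section 1]{HM}: \emph{on which other groups is there a $p>2$ for which \eqref{ae} holds for all $\delta>0$?} Our first two theorems show that this is true of all groups of step $\kappa$ precisely when $\kappa\le2$.

\begin{thm}\label{thm:two}
For each $d\ge2$ there is a constant $c_d>0$ with the following property. Let $G$ be any group of step two with $\dim\mathfrak g_1=d$, and let $2\le p\le\infty$. Then \eqref{ae} holds if
\[
\delta>\max\Big(0,\ Q\Big(\frac12-\frac1p\Big)-c_d\Big).
\]
In particular, it holds for all $\delta>0$ when $Q(\frac12-\frac1p)\le c_d$.
\end{thm}

No assumption is made on the bracket. The theorem covers, for example, the free two-step groups and all products of two-step groups.

\begin{thm}\label{thm:three}
There is a group $G_*$ of step three, with $\dim G_*=10$ and homogeneous dimension $16$, such that the following holds. Let $G=G_*^k\times G'$, where $k\ge1$ and $G'$ is stratified or trivial, and let $L$ be the sum of the sub-Laplacians of the factors. If $2<p<\infty$ and
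\[
0\le\delta<\frac k{10}\Big(\frac12-\frac1p\Big),
\]
then \eqref{ae} fails. More precisely, if $K^\delta\in L^{p'}$, which is the case when $Q(\frac12-\frac1p)<\frac12$, then some $f\in L^p(G)$ satisfies $\limsup_{t\to\infty}|S^\delta_tf|=\infty$ on a set of positive measure.
\end{thm}

The next theorem describes what survives in general.

\begin{thm}\label{thm:all}
Let $G$ have step $\kappa$ and let $2\le p\le\infty$. Then \eqref{ae} holds if
\[
\delta>\max\Big(Q\Big(\frac12-\frac1p\Big)-\frac12,\ \Big(1-\frac1\kappa\Big)Q\Big(\frac12-\frac1p\Big)\Big).
\]
\end{thm}

For $\kappa=1$ this is the theorem of \cite{CRV}. For $\kappa\ge2$ it improves the condition of \cite{MM} for every $2<p<\infty$. On $G_*^k$ and for $p$ near $2$, Theorems \ref{thm:three} and \ref{thm:all} place the critical index between $\frac1{160}Q(\frac12-\frac1p)$ and $\frac23Q(\frac12-\frac1p)$. Hence in step three the second entry of the maximum is optimal up to an absolute factor.

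We do not determine the exact critical index of a general two-step group. Our constant $c_d$ comes from a compactness argument and is not explicit.

\subsection*{A weighted maximal estimate}
As in \cite{CRV,GM,HM,JLR}, convergence is deduced from a weighted $L^2$ inequality. Let $|x|$ be the homogeneous norm defined below, and set
\[
\Psi_\alpha(x)=(1+|x|)^{-\alpha},\qquad S_*^\delta f=\sup_{t\ge1}|S_t^\delta f|.
\]

\begin{thm}\label{thm:max}
Let $\alpha>0$. The estimate
\[
\|S_*^\delta f\|_{L^2(\Psi_\alpha)}\le C\|f\|_{L^2(\Psi_\alpha)}
\]
holds in each of the following cases:
\begin{enumerate}
\item[$(i)$] $G$ has step $\kappa$ and $2\delta>\max(\alpha-1,(1-\frac1\kappa)\alpha)$;
\item[$(ii)$] $G$ has step two and $2\delta>\max(0,\alpha-2c_d)$.
\end{enumerate}
\end{thm}

Theorems \ref{thm:two} and \ref{thm:all} follow. Indeed, $L^p\subset L^2(\Psi_\alpha)$ for $\alpha>Q(1-2/p)$, and $C_c^\infty(G)$ is dense in $L^2(\Psi_\alpha)$. For $f\in C_c^\infty(G)$ we have $S_t^\delta f\to f$ uniformly by the Sobolev embedding. The integrability of $K^\delta$ is verified in \eqref{kernel} below.

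\subsubsection*{Our approach}
Following \cite{JLR}, we cut $f$ into dyadic shells and use kernel estimates in place of $A_2$ theory. What remains is a dynamical question: if a wave $e^{i\tau L}f$ starts far from a ball, what fraction of its time can it spend in that ball?

Dilations give one answer on every group (Lemma \ref{lem:trace}). This is an elementary case of Mourre's conjugate operator method \cite{Mo}, applied to stratified groups in \cite{Man}, and it yields Theorem \ref{thm:all}. It gives nothing once the ball is large enough to trap the wave.

In step two, the coordinates of a geodesic are exponential polynomials with real frequencies. By the Tur\'an--Nazarov inequality \cite{Na}, such a function cannot be small for long unless it is small throughout. Our main task is to prove the analogous statement for the noncommuting operators $e^{-i\tau L}x_ie^{i\tau L}$ (Proposition \ref{prop:main}). The fibres of $L$ are twisted Laplacians with arbitrary constant magnetic fields, whose eigenvalues may cross or vanish, and we never diagonalize them. Instead we take a high power of an averaging operator and integrate by parts in the finite-dimensional space of quadratic Hamiltonians. The idea of gaining smoothness by iteration is taken from the theory of singular Radon transforms \cite{CNSW}, and the use of analyticity to obtain uniformity from \cite{FY,SS}.

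In step three, a fast oscillation can create an inverted harmonic potential for a slow variable. A wave then leaves the ball exponentially fast, after staying in it for a logarithmic fraction of the time. This produces Theorem \ref{thm:three}.

\subsection*{Organization}
Section \ref{sec:pre} contains kernel, trace and sublevel set estimates. In Section \ref{sec:max} we deduce Theorem \ref{thm:max} from Proposition \ref{prop:main}, which is proved in Section \ref{sec:main}. Section \ref{sec:div} contains the proof of Theorem \ref{thm:three}.

\subsection*{Notation}
We extend $X_1,\dots,X_d$ to a basis $(X_i)$ adapted to the stratification, with $X_i\in\mathfrak g_{w_i}$. Let $(x_i)$ be the corresponding exponential coordinates, $|x|=\max_i|x_i|^{1/w_i}$, and $B_r=\{|x|\le r\}$. The dilations are written $r\cdot x=(r^{w_i}x_i)$. We write $m(L)f=f*K_m$. The relation $A\lesssim B$ means $A\le CB$, with $C$ independent of the functions and scales involved. The constants $C$ and $c>0$ may change from line to line.

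\section{Preliminaries}\label{sec:pre}

\subsection{Kernel estimates}
If $m$ is smooth on $[0,\infty)$ and supported in $[0,10]$, then $K_m$ is a Schwartz function, and each of its seminorms is controlled by finitely many derivatives of $m$ \cite{Hu}. If moreover $\supp m\subset[1/8,10]$, then
\begin{equation}\label{planch}
\|K_m\|_2\lesssim\|m\|_2,\qquad \|(1+|x|)^NK_m\|_2\lesssim_N\|m\|_{C^{N+1}} .
\end{equation}
See \cite{Ch,MM} and \cite[Lemma 4.3]{DOS}.

Choose a nonnegative $\phi_*\in C_c^\infty((1/4,1))$ with $\sum_{k\in\Z}\phi_*(2^ks)=1$ for $s>0$, and put $\phi(s)=s^\delta\phi_*(s)$. Then
\begin{equation}\label{dyadic}
s_+^\delta=\phi_0(s)+\sum_{T=2,4,8,\dots}T^{-\delta}\phi(Ts),
\end{equation}
where $\phi_0$ is smooth and vanishes for $s\le 1/4$. Apply the first bound in \eqref{planch} on $\{|x|\le T^{1+\ep}\}$ and the second on its complement. This shows that the kernel of $\phi(T(1-L))$ has norm $O(T^{(\alpha-1)/2+\ep})$ in $L^2(\Psi_{-\alpha})$, for all $\alpha\ge0$ and $\ep>0$. Summing in $T$ and using H\"older's inequality, we get for $p\ge 2$
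\begin{equation}\label{kernel}
K^\delta\in L^2(\Psi_{-\alpha})\ \text{ if }\ 2\delta>\alpha-1,\qquad
K^\delta\in L^{p'}\ \text{ if }\ \delta>Q\Big(\frac12-\frac1p\Big)-\frac12 .
\end{equation}

\subsection{A local $L^2$ estimate}
Fix $\varrho\in C_c^\infty((1/4,8))$ with $\varrho=1$ on $[1/2,4]$.

\begin{lemma}\label{lem:trace}
Let $G$ have step $\kappa$ and let $R\ge1$. Then
\[
\int_\R\|e^{i\tau L}\varrho(L)f\|_{L^2(B_R)}^2\,d\tau\lesssim R^\kappa\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
We first show that, for every interval $I\subset[1/8,9]$,
\begin{equation}\label{trace}
\|\chi_I(L)\chi_{B_R}\|_{2\to2}^2\lesssim R^\kappa|I| .
\end{equation}
Let $U_\theta g(x)=e^{Q\theta/2}g(e^\theta\cdot x)$. This is a unitary group with generator $A=Q/2+\sum_iw_ix_i\partial_i$. For a Schwartz function $g$ set
\[
\mathcal E(\theta)=\|\chi_I(L)U_\theta g\|_2^2=\|\chi_I(e^{2\theta}L)g\|_2^2 .
\]
Then $|\mathcal E'(\theta)|\le2\|\chi_I(e^{2\theta}L)g\|_2\|\chi_I(e^{2\theta}L)Ag\|_2$. Since $\int\chi_I(e^{2\theta}\lambda)\,d\theta\lesssim|I|$ for all $\lambda\ge0$, the function $\mathcal E$ is integrable, and
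\[
\|\chi_I(L)g\|_2^2=\mathcal E(0)\le\int|\mathcal E'|\lesssim|I|\,\|g\|_2\|Ag\|_2 .
\]
Take $g=g_0*K_m$, where $g_0$ is supported in $B_R$, and $m\in C_c^\infty((0,10))$ equals $1$ on $[1/8,9]$. We can write $A=Q/2+\sum_ip_i(x)X_i$, with $p_i$ a homogeneous polynomial of degree $w_i\le\kappa$. Also $X_ig=g_0*X_iK_m$, and $|p_i(x)|\lesssim(R+|y^{-1}x|)^\kappa$ for $y\in B_R$. Young's inequality gives $\|Ag\|_2\lesssim R^\kappa\|g_0\|_2$, and \eqref{trace} follows.

Now let $h=\varrho(L)f$. By Fourier inversion,
\begin{equation}\label{inv}
\phi(T(\lambda-L))h=\frac1{2\pi T}\int\widehat\phi(\tau/T)\,e^{i\tau(\lambda-L)}h\,d\tau .
\end{equation}
For large $T$, Plancherel's theorem in $\lambda$ and the dual form of \eqref{trace} give
\begin{align*}
\int|\widehat\phi(\tau/T)|^2\|e^{-i\tau L}h\|^2_{L^2(B_R)}d\tau
&=2\pi T^2\int\|\phi(T(\lambda-L))h\|^2_{L^2(B_R)}d\lambda\\
&\lesssim TR^\kappa\int\|\phi(T(\lambda-L))h\|_2^2\,d\lambda\lesssim R^\kappa\|h\|_2^2 .
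\end{align*}
Since $\widehat\phi(0)\ne0$, it remains to let $T\to\infty$.
\end{proof}

\subsection{Sublevel set estimates}
For a function $F$ on $[-3,3]$, write $\|F\|=\sup_{[-3,3]}|F|$. We need conditions which ensure that
\begin{equation}\label{sub}
|\{s\in[-3,3]:|F(s)|<\ep\|F\|\}|\le C\ep^c,\qquad 0<\ep<1 .
\end{equation}
The Tur\'an--Nazarov inequality \cite{Na} states the following. If $F(\tau)=\sum_{k=1}^Ma_ke^{i\lambda_k\tau}$ with $\lambda_k\in\R$, and $E$ is a measurable subset of an interval $I$, then
\[
\sup_I|F|\le(C|I|/|E|)^{M-1}\sup_E|F|.
\]
Letting frequencies coalesce, we obtain the next lemma.

\begin{lemma}\label{lem:naz}
Let $\mathbf B$ be a square matrix of size at most $M$ with purely imaginary spectrum. Let $F(\tau)$ be a linear combination of the entries of $e^{\tau\mathbf B}$. Then \eqref{sub} holds with $C,c$ depending only on $M$.
\end{lemma}

We also need a counterpart in which the matrix varies. It is important that its entries are allowed to be arbitrarily large.

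\begin{lemma}\label{lem:bautin}
Let $\mathbf B(s)$ be a matrix polynomial of size and degree at most $M$. Suppose there is a set $\Sigma\subset\C$ of at most $M$ points such that, for all complex $s$ with $|s|<8$, the spectrum of $\mathbf B(s)$ lies within distance $M$ of $\Sigma$. Let $F(s)$ be a linear combination of the entries of $e^{\mathbf B(s)}$. Then \eqref{sub} holds and $\|F'\|\le C\|F\|$, with $C,c$ depending only on $M$.
\end{lemma}

\begin{proof}
We first place $F$ in a compact analytic family. Start with the closed discs of radius $M+1$ centred at the points of $\Sigma$. Whenever two discs meet, replace them by a disc which contains both and whose radius is at most the sum of their radii. We end with at most $M$ disjoint discs, with centres $\zeta_\nu$ and radii $r_\nu\in[1,M(M+1)]$. For $|s|<8$ they cover the spectrum of $\mathbf B(s)$, and their boundaries are at distance at least $1$ from it. The Cauchy formula for $e^{\mathbf B(s)}$ and Cramer's rule give
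\begin{equation}\label{contour}
F(s)=\sum_\nu\oint_{|\zeta|=1}e^{r_\nu\zeta}\,\frac{P_\nu(\zeta,s)}{\widetilde P_\nu(\zeta,s)}\,d\zeta .
\end{equation}
Here $P_\nu$ and $\widetilde P_\nu$ are polynomials of degree at most $M^2$. The polynomial $\widetilde P_\nu$ is the multiple of $\det(\zeta_\nu+r_\nu\zeta-\mathbf B(s))$ whose coefficient vector has norm $1$. It has no zeros in the connected open set
\[
\big\{(\zeta,s):\big||\zeta|-1\big|<1/(M(M+1)),\ |s|<8\big\}.
\]
By Hurwitz's theorem, the normalized polynomials of degree at most $M^2$ with this property form a compact set. Multiplying $F$ by a constant, we may assume that all coefficients of the $P_\nu$ are bounded by $1$.

Thus $F=\Phi(\cdot,\pi)$, where $\pi=(r_\nu,P_\nu,\widetilde P_\nu)_\nu$ lies in a compact set $\mathcal K$. The function $\Phi$, given by the right side of \eqref{contour}, is holomorphic near $\{|s|\le7\}\times\mathcal K$. Apart from the number of discs, $\mathcal K$ and $\Phi$ depend only on $M$.

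Next we use Bautin's argument, cf.\ \cite{FY}. Write $\Phi(s,\pi)=\sum_ja_j(\pi)s^j$ and fix $\pi_0\in\mathcal K$. The ideal generated by the germs of all the $a_j$ at $\pi_0$ is generated by $a_0,\dots,a_k$ for some $k$. By the theorem on closure of ideals \cite[\S6.3]{Ho}, there is an arbitrarily small neighbourhood $\mathcal O$ of $\pi_0$ with the following property. Every bounded holomorphic function $a$ on $\mathcal O$ whose germ lies in this ideal satisfies
\[
|a|\le C\big(\sup_{\mathcal O}|a|\big)\max_{j\le k}|a_j|\quad\text{on }\mathcal O .
\]
We apply this to each $a_j$, for which $\sup_{\mathcal O}|a_j|\le C6^{-j}$. Covering $\mathcal K$ by finitely many such neighbourhoods, we find $k$ and $C$ such that
\[
\max_{|s|\le5}|F(s)|\le C\max_{j\le k}|a_j(\pi)| .
\]

If $F\not\equiv0$, normalize so that the last maximum equals $1$. Then $|F|\le C$ on $\{|s|\le5\}$, and $|F|\ge c$ at some point with $|s|\le1/10$. By Jensen's formula, $F$ has a bounded number of zeros in $\{|s|\le4\}$. Let $P$ be the monic polynomial with these zeros. The maximum principle and Harnack's inequality give $c\le|F/P|\le C$ on $\{|s|\le3\}$. Hence $c\le\|F\|\le C$, and \eqref{sub} follows from the corresponding bound for $P$. The bound for $F'$ follows from Cauchy's estimate.
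\end{proof}

\section{Proof of Theorem \ref{thm:max}}\label{sec:max}

When $G$ has step two, we scale the basis of $\mathfrak g_2$ so that each coordinate of the bracket is a bilinear form of norm at most $1$ on $\mathfrak g_1=\R^d$. The following is the main estimate of the paper.

\begin{prop}\label{prop:main}
There is $a=a(d)\in(0,1]$ such that the following holds on every group of step two. Let $x_i$ be one of the coordinates, and let $T,r,\Lambda>0$. If $w_i=2$, assume that $r\ge T$. Then, for $f$ supported in $\{|x_i|\ge\Lambda r\}$,
\[
\frac1T\int_{-T}^T\|e^{i\tau L}f\|^2_{L^2(\{|x_i|\le r\})}\,d\tau\le C\Lambda^{-a}\|f\|_2^2 .
\]
\end{prop}

We assume this for now and prove Theorem \ref{thm:max} with $c_d=a/2$.

\subsection{Reduction to a single scale}
In both cases of the theorem $2\delta>\alpha-1$. By \eqref{kernel} and Fatou's lemma, we may therefore assume that $f\in L^2(G)$. It suffices to prove
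\begin{equation}\label{local}
\|S_*^\delta f\|_{L^2(B_1)}\lesssim\|f\|_{L^2(\Psi_\alpha)} .
\end{equation}
Indeed, the conditions on $\delta$ are open, so \eqref{local} then holds with some $\alpha'>\alpha$ in place of $\alpha$. By dilation,
\[
\|S_*^\delta f\|^2_{L^2(B_r)}\lesssim\int|f|^2(1+|x|/r)^{-\alpha'}dx,\qquad r\ge1.
\]
Multiplying by $r^{-\alpha}$ and summing over dyadic $r$ gives the theorem.

Write $t^2=R^2\lambda$, with $R\ge1$ dyadic and $1\le\lambda\le4$. Then $S_t^\delta=\lambda^{-\delta}(\lambda-R^{-2}L)_+^\delta$, and we insert \eqref{dyadic}. The kernel of $\phi_0(\lambda-R^{-2}L)$ is $O(R^Q(1+R|x|)^{-N})$ for every $N$. This term therefore satisfies \eqref{local}, by the Hardy--Littlewood maximal theorem for the part of $f$ near $B_1$ and by the Cauchy--Schwarz inequality for the rest. For the other terms set
\[
\mathfrak M_{T,R}f=\sup_{1\le\lambda\le4}|\phi(T(\lambda-R^{-2}L))f| .
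\]
Let $2\delta_0$ denote the maximum which appears in $(i)$ or $(ii)$. It is enough to show that, for every $\ep>0$,
\begin{equation}\label{piece}
\big\|\sup_R\mathfrak M_{T,R}f\big\|_{L^2(B_1)}\lesssim_\ep T^{\delta_0+C\ep}\|f\|_{L^2(\Psi_\alpha)} .
\end{equation}

By \eqref{inv} and the Cauchy--Schwarz inequality, for any measurable set $B$,
\begin{equation}\label{time}
\|\mathfrak M_{T,1}f\|_{L^2(B)}^2\lesssim\frac1T\int|\widehat\phi(\tau/T)|\,\|e^{-i\tau L}f\|_{L^2(B)}^2\,d\tau .
\end{equation}
Since $\mathfrak M_{T,1}f=\mathfrak M_{T,1}\varrho(L)f$, we may also replace $f$ by $\varrho(L)f$ on the right.

\subsection{Decomposition into shells}
Let $f_0=f\chi_{B_{C_0}}$. For $j\ge1$, let $f_j$ be the restriction of $f$ to $\{C_02^{j-1}<|y|\le C_02^j\}$. We take $C_0$ so large that $|y|\ge2^j$ and $|y^{-1}x|\ge2^j$ for all $y$ in this set and all $x\in B_1$. Note that $\|f_j\|_2\lesssim2^{j\alpha/2}\|f\|_{L^2(\Psi_\alpha)}$.

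By \eqref{time} and dilation,
\[
\sum_R\|\mathfrak M_{T,R}f_0\|_2^2\lesssim\sum_R\|\varrho(R^{-2}L)f_0\|_2^2\lesssim\|f_0\|_2^2 .
\]
If $j\ge1$ and $x\in B_1$, then \eqref{planch} gives
\[
\mathfrak M_{T,R}f_j(x)\lesssim_N R^{Q/2}T^{N+1}(2^jR)^{-N}\|f_j\|_2 .
\]
Taking $N$ large, we see that the pairs $(j,R)$ with $2^jR\ge T^{1+\ep}$ contribute $O(\|f\|_{L^2(\Psi_\alpha)})$ to \eqref{piece}. Only $O((\log T)^2)$ pairs remain, so we can estimate them one at a time.

\subsubsection*{Case $(i)$}
By dilation, \eqref{time} with $B=B_R$, and Lemma \ref{lem:trace},
\begin{equation}\label{mourre}
\|\mathfrak M_{T,R}f_j\|_{L^2(B_1)}\lesssim\min(1,R^\kappa/T)^{1/2}\|f_j\|_2 .
\end{equation}
For $2^jR\le T^{1+\ep}$, the right side is at most a constant times
\[
T^{\ep\alpha/2}\min(1,R^\kappa/T)^{1/2}(T/R)^{\alpha/2}\|f\|_{L^2(\Psi_\alpha)}.
\]
As a function of $R\ge1$, this is largest at $R=1$ or at $R=T^{1/\kappa}$. These two values give the exponents $(\alpha-1)/2$ and $(1-1/\kappa)\alpha/2$, which proves \eqref{piece}.

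\subsubsection*{Case $(ii)$}
Since $2^j\le T^{1+\ep}$, it suffices to show that, with $\Lambda=2^j$,
\begin{equation}\label{gain}
\|\mathfrak M_{T,R}f_j\|^2_{L^2(B_1)}\lesssim\Lambda^{-a}\|f_j\|_2^2 .
\end{equation}
If $T\ge\Lambda R^2$, this follows from \eqref{mourre}. Suppose that $T<\Lambda R^2$. After a dilation, we must estimate $\mathfrak M_{T,1}g$ on $B_R$, where $g$ is supported in $\{|x|\ge\Lambda R\}$. Splitting $g$ into $\dim G$ pieces, we may assume that it is supported in $\{|x_i|\ge(\Lambda R)^{w_i}\}$ for a single $i$.

For $n\ge0$, apply Proposition \ref{prop:main} with $2^nT$ in place of $T$. We take $r=R$ if $w_i=1$, and $r=2^n\Lambda R^2$ if $w_i=2$. In either case $B_R\subset\{|x_i|\le r\}$ and $|x_i|\ge2^{-n}\Lambda r$ on $\supp g$. Hence
\[
\frac1T\int_{|\tau|\le2^nT}\|e^{-i\tau L}g\|^2_{L^2(B_R)}\,d\tau\lesssim4^n\Lambda^{-a}\|g\|_2^2 .
\]
Now \eqref{gain} follows from \eqref{time} and the rapid decay of $\widehat\phi$. \qed

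\section{Proof of Proposition \ref{prop:main}}\label{sec:main}
In this section all constants depend only on $d$.

\subsection{Reduction to twisted Laplacians}
Let $J$ and $J'$ be real skew-symmetric $d\times d$ matrices with $\|J'\|\le1$, and let $b\in\R^d$. We impose no bound on $J$ or $b$. On $\mathcal H=L^2(\R^d)$, with $D=-i\nabla_z$, consider
\begin{equation}\label{Hs}
H_s=\big|D+\tfrac12J_sz+sb\big|^2,\qquad J_s=J+sJ',\qquad U(\tau,s)=e^{i\tau H_s}.
\end{equation}
For $v\in L^2([-1,1];\mathcal H)$ and $0<h<1$, define
\[
\mathcal Rv(s)=\int_{-1}^1U(\tau,s)v(\tau)\,d\tau,\qquad \Delta_hw(s)=w(s+h)-w(s).
\]

\begin{prop}\label{prop:holder}
There are $C$ and $c\in(0,1/2]$, depending only on $d$, such that
\[
\|\Delta_h\mathcal Rv\|_{L^2([-1,1];\mathcal H)}\le Ch^c\|v\|_{L^2([-1,1];\mathcal H)} .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By dilation we may assume that $T=1$, so that $r\ge1$ if $w_i=2$. We may also assume that $\Lambda>2$. Write $x=(z,u)$ according to the two layers. The Fourier transform in $u$ turns $L$ into the family $|D+\frac12J^\mu z|^2$, where $\langle J^\mu z,z'\rangle=\mu\cdot[z,z']$.

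Let $\mathsf e_s$ denote multiplication by $e^{isx_i/r}$, and put $L_s=\mathsf e_{-s}L\,\mathsf e_s$. This operator commutes with translations in $u$. Its fibre at $\mu$ has the form \eqref{Hs} with $J=J^\mu$. Here $(J',b)=(0,e_i/r)$ if $w_i=1$, and $(J',b)=(J^{e_i}/r,0)$ if $w_i=2$. In both cases $\|J'\|\le1$. Integrating in $\mu$, we see that Proposition \ref{prop:holder} also holds with $\mathcal H=L^2(G)$ and $U(\tau,s)=e^{i\tau L_s}$.

Let $g\in L^2([-1,1]\times G)$ be supported in $\{|x_i|\le r\}$, and set $\Phi=\int_{-1}^1e^{i\tau L}g(\tau)\,d\tau$. The functions $g_k=(x_i/r)^kg$ satisfy $\|g_k\|_2\le\|g\|_2$, and
\[
\mathsf e_{-s}\Phi=\int_{-1}^1e^{i\tau L_s}\mathsf e_{-s}g(\tau)\,d\tau=\sum_{k\ge0}\frac{(-is)^k}{k!}\,\mathcal Rg_k(s).
\]
The norm $\|\mathsf e_{-s-h}\Phi-\mathsf e_{-s}\Phi\|_2$ does not depend on $s$. Taking the $L^2$ norm in $s\in[-1,1]$ and applying Proposition \ref{prop:holder} to each term, we get
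\[
\|(\mathsf e_{-h}-1)\Phi\|_2\lesssim h^c\|g\|_2 .
\]
If $|x_i|\ge\Lambda r$, the mean of $|e^{-ihx_i/r}-1|^2$ over $0<h<2/\Lambda$ is at least $1$. Therefore $\|\Phi\|_{L^2(\{|x_i|\ge\Lambda r\})}\lesssim\Lambda^{-c}\|g\|_2$. By duality this is the assertion, with $a=2c$.
\end{proof}

\subsection{Quadratic Hamiltonians}
Let $\mathfrak q$ be the space of Weyl quantizations of real polynomials in $(z,D)$ of degree at most two, and let $q=\dim\mathfrak q$. The operators $U(\tau,s)$ preserve the Schwartz space and act on it smoothly in $(\tau,s)$; see \cite[Chapter 4]{Fo} for the metaplectic calculus. For $\omega=(\tau,s)$, the map
\[
\Ad(\omega)P=U(\omega)PU(\omega)^{-1}
\]
preserves $\mathfrak q$ and its filtration by degree. It equals $e^{\tau\ad H_s}$, where $(\ad H)P=i[H,P]$. Put
\[
Y(\tau,s)=\int_0^\tau\Ad(\tau',s)\,\partial_sH_s\,d\tau'\in\mathfrak q .
\]
Duhamel's formula gives
\begin{equation}\label{duhamel}
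\partial_sU(\tau,s)=iY(\tau,s)U(\tau,s)=-iU(\tau,s)Y(-\tau,s).
\end{equation}
With $\pi^s=D+\frac12J_sz+sb$, a direct computation shows that
\begin{equation}\label{flow}
i[H_s,z]=2\pi^s,\qquad i[H_s,\pi^s]=2J_s\pi^s .
\end{equation}
Let $\Omega=[-3,3]^2$.

\begin{lemma}\label{lem:remez}
Let $F(\tau,s)$ be a polynomial of degree at most $q$, with arbitrary coefficients, in the entries of $\Ad(\tau,s)$ and $Y(\tau,s)$. On $\Omega$, the estimate \eqref{sub} holds in each variable when the other is fixed. Moreover $\sup_\Omega|\partial_sF|\le C\sup_\Omega|F|$.
\end{lemma}

\begin{proof}
On $\mathfrak q\oplus\R$ we have
\[
\begin{pmatrix}\Ad(\tau,s)&Y(\tau,s)\\0&1\end{pmatrix}=e^{\tau\mathbf B_0(s)},\qquad
\mathbf B_0(s)=\begin{pmatrix}\ad H_s&\partial_sH_s\\0&0\end{pmatrix}.
\]
One entry of this exponential is $1$. Hence $F$ is a linear combination of the entries of its $q$-th tensor power. That power equals $e^{\tau\mathbf B(s)}$, where $\mathbf B(s)$ is a matrix polynomial of degree at most two.

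By \eqref{flow}, each eigenvalue of $\mathbf B(s)$ is a sum of at most $2q$ eigenvalues of $2J_s$. This remains true for complex $s$, by polynomial identity. For real $s$ these sums are purely imaginary, so Lemma \ref{lem:naz} applies in $\tau$. Since $J$ is normal and $\|J'\|\le1$, the spectrum of $J_s$ lies within distance $|s|$ of that of $J$. So Lemma \ref{lem:bautin} applies to $\tau\mathbf B(s)$ for each $|\tau|\le3$.
\end{proof}

Next, let
\[
\mathcal S_k=\{\Ad(\omega_1)\cdots\Ad(\omega_k)Y(\omega_0):\omega_0,\dots,\omega_k\in\Omega\}.
\]
These sets are compact, and they increase with $k$ because $\Ad(0,s)=I$. Put $k_0=2^q$, and let $\mathcal B$ be the convex hull of $\mathcal S_{k_0}\cup(-\mathcal S_{k_0})$. The set $\mathcal B$ can be very eccentric, but longer products enlarge it only by a bounded factor.

\begin{lemma}\label{lem:stab}
For each $k$ we have $\mathcal S_k\subset C\mathcal B$, with $C$ depending only on $k$ and $d$.
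\end{lemma}

\begin{proof}
We use a theorem of Procesi \cite[Theorem 3.4]{Pr}. A product $A_1\cdots A_k$ of $q\times q$ matrices is a linear combination of products of fewer than $2^q$ of the $A_j$, the empty product included. The coefficients are universal polynomials in the traces of products of the $A_j$. It therefore suffices to bound the trace of $\Ad(\omega_1)\cdots\Ad(\omega_j)$ in terms of $j$ and $d$.

This trace equals $1+\operatorname{tr}\Gamma+\operatorname{tr}\operatorname{Sym}^2\Gamma$, where $\Gamma$ is the map induced by the product on polynomials of degree one modulo constants. By \eqref{flow},
\[
\Ad(\tau,s)\pi^s=e^{2\tau J_s}\pi^s,\qquad \Ad(\tau,s)z=z+2\int_0^\tau e^{2\tau'J_s}\pi^s\,d\tau' ,
\]
and $e^{2\tau J_s}$ is orthogonal. Also $\pi^s=\pi^0+\frac s2J'z$ modulo constants. Thus each factor of $\Gamma$ has a bounded matrix in the basis $(z,\pi^0)$.
\end{proof}

\subsection{Long products are smoothing}
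Put $N=(2k_0+2)q$. Fix $\beta\in C_c^\infty((-3,3))$ with $0\le\beta\le1$ and $\beta=1$ on $[-2,2]$. For $\boldsymbol\omega=(\omega_1,\dots,\omega_N)\in\Omega^N$, where $\omega_j=(\sigma_j,s_j)$, set
\[
W(\boldsymbol\omega)=U(\omega_1)\cdots U(\omega_N),\qquad
\mathcal W(\boldsymbol\sigma)=\int W(\boldsymbol\omega)\prod_{j=1}^N\beta(s_j)\,ds_1\cdots ds_N .
\]

\begin{lemma}\label{lem:smooth}
For $0<\ep<1/2$ there is a decomposition $\mathcal W(\boldsymbol\sigma)=\mathcal G(\boldsymbol\sigma)+\mathcal E(\boldsymbol\sigma)$ such that
\[
\int_{[-3,3]^N}\|\mathcal E(\boldsymbol\sigma)\|\,d\boldsymbol\sigma\le C\ep^c,\qquad
\|Y(\omega_0)\mathcal G(\boldsymbol\sigma)v\|\le C\ep^{-2}\|v\|
\]
for all $\omega_0\in\Omega$, $\boldsymbol\sigma\in[-3,3]^N$ and Schwartz functions $v$.
\end{lemma}

\begin{proof}
By \eqref{duhamel},
\begin{equation}\label{Z}
\partial_{s_j}W=iZ_jW,\qquad Z_j(\boldsymbol\omega)=\Ad(\omega_1)\cdots\Ad(\omega_{j-1})Y(\omega_j).
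\end{equation}
Let $V$ be the span of $\mathcal B$ and $n=\dim V\le q$. If $n=0$ we take $\mathcal G=\mathcal W$. Otherwise choose $P_1,\dots,P_n\in\mathcal S_{k_0}$ which maximize the absolute value of the determinant on $V$, and normalize so that $\det(P_1,\dots,P_n)=1$. By Cramer's rule, every element of $\mathcal B$ has coordinates at most $1$ in absolute value in this basis. By Lemma \ref{lem:stab}, all the $Z_j$ lie in $C\mathcal B\subset V$.

Let $j_l=(l-1)(2k_0+2)+k_0+1$ for $1\le l\le n$, and define
\[
\Theta(\boldsymbol\omega)=\det(Z_{j_1},\dots,Z_{j_n}).
\]
Let $\Theta_l$ be the same determinant with $Z_{j_l}$ replaced by $Y(\omega_0)$. Then $|\Theta|,|\Theta_l|\le C$ on $\Omega^N$, and
\begin{equation}\label{cramer}
\Theta\,Y(\omega_0)=\sum_{l=1}^n\Theta_lZ_{j_l}.
\end{equation}
Compose the determinant with a fixed projection of $\mathfrak q$ onto $V$. We then see that, as functions of a single $\omega_j$, both $\Theta$ and $\Theta_l$ have the form considered in Lemma \ref{lem:remez}. Consequently
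\begin{equation}\label{deriv}
|\partial_{s_j}\Theta|+|\partial_{s_j}\Theta_l|\le C\quad\text{on }\Omega^N .
\end{equation}

We claim that $\Theta(\boldsymbol\omega^*)=1$ for some $\boldsymbol\omega^*\in\Omega^N$. For $\omega=(\sigma,s)$ let $\bar\omega=(-\sigma,s)$, so that $\Ad(\bar\omega)=\Ad(\omega)^{-1}$. Write $P_l=\Ad(\nu_1)\cdots\Ad(\nu_{k_0})Y(\nu_0)$, and let the $l$-th block of $2k_0+2$ entries of $\boldsymbol\omega^*$ be
\[
\nu_1,\dots,\nu_{k_0},\ \nu_0,\ \bar\nu_0,\ \bar\nu_{k_0},\dots,\bar\nu_1 .
\]
The product of the maps $\Ad$ over each block is the identity. Hence $Z_{j_l}(\boldsymbol\omega^*)=P_l$ for all $l$, which proves the claim.

Now suppose that $|\Theta(\boldsymbol\omega)|<\ep$. Replace the $2N$ real coordinates of $\boldsymbol\omega^*$ by those of $\boldsymbol\omega$, one at a time. At one of these steps, a nonzero value of $|\Theta|$ is multiplied by a factor less than $\ep^{1/(2N)}$. Given the preceding coordinates, Lemma \ref{lem:remez} confines the coordinate changed at that step to a set of measure $O(\ep^c)$. By Fubini's theorem,
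\begin{equation}\label{small}
|\{\boldsymbol\omega\in\Omega^N:|\Theta(\boldsymbol\omega)|<\ep\}|\le C\ep^c,\qquad 0<\ep<1.
\end{equation}

Let $\theta:\R\to[0,1]$ be smooth, with $\theta=0$ on $[-1,1]$ and $\theta=1$ outside $(-2,2)$. Define
\[
\mathcal G(\boldsymbol\sigma)=\int\theta(\Theta/\ep)\,W\prod_j\beta(s_j)\,ds_1\cdots ds_N .
\]
Since $W$ is unitary, \eqref{small} gives the bound for $\mathcal E=\mathcal W-\mathcal G$. By \eqref{Z}, \eqref{cramer} and integration by parts,
\[
Y(\omega_0)\mathcal G(\boldsymbol\sigma)v
=i\sum_{l=1}^n\int\partial_{s_{j_l}}\Big(\theta(\Theta/\ep)\frac{\Theta_l}{\Theta}\prod_j\beta(s_j)\Big)Wv\,ds_1\cdots ds_N .
\]
By \eqref{deriv}, the scalar factor in the integrand is $O(\ep^{-2})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:holder}}
Regard $\mathcal R$ as a map into $\mathcal X=L^2(\beta\,ds;\mathcal H)$, and $\Delta_h$ as a map from $\mathcal X$ to $L^2([-1,1];\mathcal H)$. Both have norm $O(1)$. Let $\mathcal A=\mathcal R\mathcal R^*\ge0$. By H\"older's inequality for its spectral measure,
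\[
\langle\mathcal Aw,w\rangle\le\langle\mathcal A^{N+1}w,w\rangle^{\frac1{N+1}}\|w\|^{\frac{2N}{N+1}} .
\]
Applying this to vectors $w=\Delta_h^*w'$, we obtain
\begin{equation}\label{power}
\|\Delta_h\mathcal R\|^2\lesssim\|\Delta_h\mathcal A^{N+1}\|^{\frac1{N+1}} .
\end{equation}

Since $U(-\tau,s)U(\tau',s)=U(\tau'-\tau,s)$, we have
\[
\mathcal A^{N+1}w(s)=\int_{[-1,1]^{N+1}}\int U(\tau_0,s)\,\mathcal W(\boldsymbol\sigma)\,U(-\tau_N,s')\,w(s')\beta(s')\,ds'\,d\tau_0\cdots d\tau_N ,
\]
where $\sigma_j=\tau_j-\tau_{j-1}\in[-2,2]$. For $|\tau_0|,|s|\le1$, the second formula in \eqref{duhamel} and Lemma \ref{lem:smooth} give
\[
\|(U(\tau_0,s+h)-U(\tau_0,s))\mathcal W(\boldsymbol\sigma)\|\le Ch\ep^{-2}+2\|\mathcal E(\boldsymbol\sigma)\| .
\]
Integrating in $\tau_0$ and $\boldsymbol\sigma$, we find $\|\Delta_h\mathcal A^{N+1}\|\lesssim h\ep^{-2}+\ep^c$. Taking $\ep=h^{1/3}/3$ and using \eqref{power} completes the proof. \qed

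\section{Divergence in step three}\label{sec:div}

We now prove Theorem \ref{thm:three}. On $\R^3\times\R^7$, with coordinates $z=(z_0,z_1,z_2)$ and $y=(y_1,\dots,y_7)$, consider
\[
Y_1=\partial_{y_1}+z_0\partial_{y_3}+z_1\partial_{y_4}+z_2\partial_{y_5}+z_0z_2\partial_{y_7},\qquad
Y_2=\partial_{y_2}+z_2\partial_{y_6}.
\]
These fields and the $\partial_{z_j}$ are left invariant for the group law
\[
(z,y)(z',y')=(z+z',\,y+e^{z_0N_0+z_1N_1+z_2N_2}y').
\]
Here the commuting matrices $N_j$ act by
\begin{gather*}
N_0e_1=e_3,\quad N_0e_5=e_7,\qquad N_1e_1=e_4,\\
N_2e_1=e_5,\quad N_2e_2=e_6,\quad N_2e_3=e_7,
\end{gather*}
and annihilate the other basis vectors. This is the group $G_*$. It is stratified of step three. The $z_j$ have weight $1$, and $y_1,\dots,y_7$ have weights $(w_i')=(1,1,2,2,2,2,3)$. Its sub-Laplacian is $-\Delta_z-Y_1^2-Y_2^2$.

Let $G=G_*^k\times G'$. For a large parameter $\ell$ we put
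\[
R=\ell^{0.6},\qquad \rho=\ell^{0.7},\qquad B^*=B_RB_R .
\]
The next lemma provides a function with spectral width $1/\ell$ which spreads far beyond $B_R$ within a time $\ell\log\ell$.

\begin{lemma}\label{lem:wave}
There are $f,g\in L^2(G)$ with norms $1+o(1)$, and a time $\tau_0\in(0,\ell\log\ell]$, such that, as $\ell\to\infty$,
\begin{gather}
\|(L-5k)g\|_2\le C\ell^{-1},\qquad \|g\|_{L^2(B_R)}\ge c,\label{w1}\\
\|e^{i\tau_0(L-5k)}f-g\|_2=o(1),\label{w2}\\
\sup_x\|f\|^2_{L^2(B^*x)}\le C\ell^{-k/10}.\label{w3}
\end{gather}
\end{lemma}

Assuming the lemma, we finish the proof. The randomization below is in the spirit of Stein's maximal principle \cite{St}.

\begin{proof}[Proof of Theorem \ref{thm:three}]
The statement about $K^\delta$ follows from \eqref{kernel}. Suppose that $K^\delta\in L^{p'}$, and that $\limsup_t|S_t^\delta F|<\infty$ a.e.\ for every $F\in L^p$. We shall show that $\delta\ge\frac k{10}(\frac12-\frac1p)$.

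The function $t\mapsto S_t^\delta F(x)$ is continuous, and it is bounded on bounded intervals. Hence $\mathcal MF=\sup_{t>0}|S_t^\delta F|$ is finite a.e. By Banach's continuity principle on $B_1$, followed by a dilation, there is $C_1$ such that
\begin{equation}\label{banach}
|\{x\in B_R:\mathcal MF(x)>C_1R^{-Q/p}\|F\|_p\}|\le|B_R|/4,\qquad F\in L^p .
\end{equation}

Let $m_0\in C_c^\infty(\R)$ satisfy $0\le m_0\le1$ and $m_0=1$ on $[-C_2,C_2]$, and put
\[
m(\lambda)=e^{i\tau_0(\lambda-5k)}m_0(\ell(\lambda-5k)).
\]
By \eqref{w1} and \eqref{w2}, $\|m(L)f-g\|_2\le C/C_2+o(1)$. Fixing $C_2$ large, we obtain
\begin{equation}\label{lower}
\vartheta:=\|m(L)f\|_{L^2(B_R)}\ge c>0 .
\end{equation}
We use the subordination formula
\[
m(\lambda)=c_\delta\int m^{(\delta+1)}(t)(t-\lambda)_+^\delta\,dt,
\]
where $m^{(\delta+1)}$ is the Weyl derivative, which vanishes to the right of $\supp m$. By scaling, $\|m^{(\delta+1)}\|_1\lesssim\ell^\delta(\log\ell)^C$. Thus $K_m\in L^{p'}$ and
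\begin{equation}\label{subord}
|m(L)F|\lesssim\ell^\delta(\log\ell)^C\mathcal MF .
\end{equation}

Let $(h_i)$ be an orthonormal basis of $L^2(B^*)$, let $(\xi_i)$ be independent standard complex Gaussian variables, and put $F=\sum_i\xi_i\,h_i*f$. The variance of $F(x)$ is
\[
\mathcal N(x)^2=\int_{B^*}|f(y^{-1}x)|^2dy .
\]
We have $\|\mathcal N\|_2^2\lesssim R^Q$. Since $B^*$ is symmetric, \eqref{w3} gives $\|\mathcal N\|_\infty^2\lesssim\ell^{-k/10}$. The series therefore converges in $L^p$ almost surely, and
\[
(\mathbb E\|F\|_p^p)^{1/p}\lesssim\|\mathcal N\|_p\lesssim R^{Q/p}\ell^{-\frac k{10}(\frac12-\frac1p)} .
\]
By left invariance, $m(L)F(x)$ is a Gaussian variable with variance $\int_{B^*}|m(L)f(y^{-1}x)|^2dy$. This is at least $\vartheta^2$ when $x\in B_R$. So $|m(L)F(x)|\le\vartheta/10$ with probability at most $1/100$.

By Chebyshev's inequality, there is a realization with $\|F\|_p\lesssim\|\mathcal N\|_p$ and with $|m(L)F|>\vartheta/10$ on at least half of $B_R$. Comparing this with \eqref{banach}, \eqref{lower} and \eqref{subord}, we get
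\[
1\lesssim\ell^{\delta-\frac k{10}(\frac12-\frac1p)}(\log\ell)^C .
\]
It remains to let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:wave}]
It suffices to treat $G=G_*$ and then take tensor products. On the factor $G'$ we use, for both $f$ and $g$, an $L^2$-normalized dilate of a fixed bump function, supported in $B_R$. The sub-Laplacian of $G'$ maps it to a function of norm $O(R^{-2})$. This is harmless, since $R^{-2}\ell\log\ell\to0$.

On $G_*$ we use a Born--Oppenheimer ansatz. Write $z'=(z_1,z_2)$. The Fourier transform in $y$ turns $L$ into
\[
L^\eta=-\partial_{z_0}^2-\Delta_{z'}+|A_\eta(z_0)z'+b_\eta(z_0)|^2,
\]
where
\[
A_\eta(z_0)=\begin{pmatrix}\eta_4&\eta_5+\eta_7z_0\\0&\eta_6\end{pmatrix},\qquad
b_\eta(z_0)=\begin{pmatrix}\eta_1+\eta_3z_0\\ \eta_2\end{pmatrix}.
\]

\emph{The fast variables.} Let $A$ be near $A^0=\operatorname{diag}(1,2)$, with singular values $\mu_-<\mu_+$, and let $b$ be near $0$. The oscillator $-\Delta_{z'}+|Az'+b|^2$ has the eigenvalue $E(A)=3\mu_-+\mu_+$. A corresponding normalized eigenfunction $\Phi(A,b;z')$ is an affine function times a Gaussian, and it depends smoothly on $(A,b)$.

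For $A(t)=\left(\begin{smallmatrix}1&t\\0&2\end{smallmatrix}\right)$ we have $(\mu_++\mu_-)^2=9+t^2$ and $(\mu_+-\mu_-)^2=1+t^2$. Therefore
\[
E(A(t))=2\sqrt{9+t^2}-\sqrt{1+t^2}=5-t^2/6+O(t^4).
\]
The negative sign of the quadratic term drives the construction.

Let $\eta^0=(0,0,0,1,0,2,\sqrt6/\ell)$. Suppose that $|\eta_i-\eta_i^0|\le R^{-w_i'}$ for all $i$, and that $|z_0|\le\ell^{0.72}$. Then
\begin{gather*}
A_\eta(z_0)=A(\sqrt6z_0/\ell)+O(\ell^{-1.08}),\qquad b_\eta(z_0)=O(\ell^{-0.48}),\\
|\partial_{z_0}A_\eta|+|\partial_{z_0}b_\eta|\lesssim\ell^{-1}.
\end{gather*}
Since $(z_0/\ell)^4\le\ell^{-1.12}$, it follows that
\begin{equation}\label{BO}
E(A_\eta(z_0))=5-z_0^2/\ell^2+O(\ell^{-1.08}).
\end{equation}

\emph{The slow variable.} Let $\zeta(\tau)=\cosh(2\tau/\ell)+i\sinh(2\tau/\ell)$, and set
\[
\gamma(\tau,z_0)=(\pi\ell)^{-1/4}\zeta(\tau)^{-1/2}\exp\Big(\frac{i\zeta'(\tau)}{4\zeta(\tau)}z_0^2\Big).
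\]
Since $\zeta''=4\zeta/\ell^2$, this function solves
\[
i\partial_\tau\gamma=(-\partial_{z_0}^2-z_0^2/\ell^2)\gamma .
\]
With $r(\tau)=(\ell\cosh(4\tau/\ell))^{1/2}$, it satisfies
\[
|\gamma|^2=\pi^{-1/2}r(\tau)^{-1}e^{-z_0^2/r(\tau)^2},\qquad |\partial_{z_0}\gamma|=\ell^{-1}|z_0||\gamma| .
\]
Define $\tau_0>0$ by $r(\tau_0)=\rho$. Then $\tau_0\le\ell\log\ell$ for large $\ell$.

\emph{The approximate solution.} Let $\chi\in C_c^\infty((-1,1))$ satisfy $0\le\chi\le1$ and $\chi=1$ near $0$. Set
\[
\psi_\eta(\tau,z)=\chi(z_0/\ell^{0.72})\,\gamma(\tau,z_0)\,\Phi(A_\eta(z_0),b_\eta(z_0);z').
\]
For $0\le\tau\le\tau_0$ we have $\|\psi_\eta(\tau)\|_2=1+o(1)$, and we claim that
\begin{equation}\label{residual}
\|(i\partial_\tau-L^\eta+5)\psi_\eta(\tau)\|_2\lesssim\ell^{-1.08}.
\end{equation}
Indeed, the error in \eqref{BO} contributes $O(\ell^{-1.08})$. The terms $\partial_{z_0}\gamma\,\partial_{z_0}\Phi$ and $\gamma\,\partial_{z_0}^2\Phi$ contribute $O(\ell^{-1.28})$ and $O(\ell^{-2})$. The terms in which $\chi$ is differentiated are $O(\ell^{-N})$ for every $N$, because $r(\tau)\le\ell^{0.7}$.

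By Duhamel's formula and \eqref{residual},
\[
\|e^{i\tau_0(L^\eta-5)}\psi_\eta(\tau_0)-\psi_\eta(0)\|_2\lesssim\ell^{-0.08}\log\ell .
\]
Since $\|\partial_\tau\gamma(0,\cdot)\|_2\lesssim\ell^{-1}$, \eqref{residual} also gives $\|(L^\eta-5)\psi_\eta(0)\|_2\lesssim\ell^{-1}$. All these bounds are uniform in $\eta$.

Let $\varphi(\eta)$ be the $L^2$-normalized multiple of $\prod_i\chi(R^{w_i'}(\eta_i-\eta_i^0))$. Define $g$ and $f$ through their unitary Fourier transforms in $y$:
\[
\widehat g(z,\eta)=\varphi(\eta)\psi_\eta(0,z),\qquad \widehat f(z,\eta)=\varphi(\eta)\psi_\eta(\tau_0,z).
\]
Plancherel's theorem gives \eqref{w2} and the first bound in \eqref{w1}.

Up to $o(1)$ in $L^2$, the function $g$ equals $\check\varphi(y)\gamma(0,z_0)\Phi(A^0,0;z')$. The last two factors are concentrated where $|z|\lesssim\ell^{1/2}=o(R)$. The modulus of the first is a normalized dilate, at scale $R$, of a fixed continuous function which does not vanish at the origin. This gives the second bound in \eqref{w1}.

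Finally,
\[
\iint|f|^2\,dz'dy\le|\gamma(\tau_0,z_0)|^2\le\rho^{-1}
\]
for every $z_0$. The coordinate $z_0$ is a homomorphism, so it ranges over an interval of length $O(R)$ on $B^*x$. Hence $\|f\|^2_{L^2(B^*x)}\lesssim R/\rho=\ell^{-1/10}$, which is \eqref{w3}.
\end{proof}

\end{document}
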